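\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{On the mixing time of the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Brownian motion on the space of $n$-dimensional lattices of covolume one has a cutoff as $n\to\infty$.
From every semistable lattice it mixes in total variation at time $\frac{3\log n}{2n}$, and in $L^2$ at twice this time.
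We also show that a random sublattice of index $d$, slightly perturbed, becomes Haar distributed at the sharp threshold $d=n^{(1/2+o(1))n}$.
Our main tool is a form of Sarnak's density hypothesis for $GL(n,\Z)$ which is uniform in the rank.
We prove it by comparing the heat kernel with Hecke translates of a Gaussian kernel, whose mean square can be bounded by the geometry of numbers.
\end{abstract}

\maketitle

\section{Introduction}
The theory of random lattices dates from 1945, when Siegel \cite{Si} proved his mean value theorem for the invariant probability measure $\omega$ on the lattices of covolume one in $\R^n$.
Up to isometry, these lattices form the locally symmetric space
\[ X=K\backslash G/\Gamma, \]
where $G=\{g\in GL(n,\R):|\det g|=1\}$, $K=O(n)$ and $\Gamma=GL(n,\Z)$.
The usual way to sample from $\omega$ is to start at a given lattice and make a long random move.
In 2001, Clozel, Oh and Ullmo \cite{COU} proved that Hecke points equidistribute with a power saving, and in 2003 Goldstein and Mayer \cite{GM} studied the resulting recipe of choosing a random sublattice of $\Z^n$ of large index $d$.

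These results concern a fixed dimension, whereas random lattices are mostly used when $n$ is large.
Recently de Boer, Page, Toma and Wesolowski \cite{BPTW} asked how the rate of equidistribution of a smoothed point mass depends on the rank and on the starting lattice.
For reductions between lattice problems one needs $d=n^{O(n)}$, and their explicit bounds reach this range for balanced modules of fixed rank over number fields of large degree.

The same question has a separate history in probability.
Since the work of Diaconis and Shahshahani \cite{DS} in 1981, many sequences of Markov processes have been found to have a \emph{cutoff}: the distance to equilibrium falls from nearly $1$ to nearly $0$ in a time which is negligible against the mixing time.
M\'eliot \cite{Me} proved this for Brownian motion on the classical compact symmetric spaces of growing dimension.
For quotients of a fixed tree, building or hyperbolic space by smaller and smaller groups, cutoff follows from sufficiently strong spectral information, by work of Lubetzky and Peres \cite{LP}, Golubev and Kamber \cite{GK1}, Chapman and Parzanchevski \cite{CP}, and Bordenave and Mathien \cite{BM}.
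The spaces $X$ belong to neither class.
They are not compact, their rank grows, and their spectrum contains representations which are very far from tempered.
As far as we know, even the order of magnitude of their mixing time was unknown, and the main result of this paper determines it asymptotically.

Write the singular values of $g\in G$ as $e^{H_1}\ge\dots\ge e^{H_n}$, and normalize the metric on $K\backslash G$ so that $Kg$ has distance $(\sum H_j^2)^{1/2}$ from $K$.
Let $p_t(L,\cdot)$ be the density, with respect to $\omega$, of the Brownian motion on $X$ generated by the Laplacian and started at $L$.
A lattice of covolume one is \emph{semistable} if its sublattices of every rank have determinant at least one.
This includes $\Z^n$ and all integral unimodular lattices, and the measure of the semistable lattices tends to $1$ with $n$ \cite{SW}.

\begin{thm}\label{thm:cutoff}
Put
\[ t_-=\frac{3}{2n}(\log n-3\log\log n),\qquad t_+=\frac{3}{2n}(\log n+9\log\log n). \]
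As $n\to\infty$, uniformly over the semistable lattices $L\in X$,
\begin{align*}
\tfrac12\norm{p_t(L,\cdot)-1}_1&\to\begin{cases}1&\text{if } t\le t_-,\\ 0&\text{if } t\ge t_+,\end{cases}\\
\norm{p_t(L,\cdot)-1}_2&\to\begin{cases}\infty&\text{if } t\le 2t_-,\\ 0&\text{if } t\ge 2t_+.\end{cases}
\end{align*}
\end{thm}

Some condition on $L$ is necessary, since a lattice high in the cusp takes arbitrarily long to come down.
The same method treats Hecke points and expanding spheres.
Set
\[ S(g)=\sum_{i<j}(H_i-H_j). \]

\begin{thm}\label{thm:hecke}
Let $n$ be large, $L\in X$ semistable, $g\in G$ and $d\ge1$ an integer.
Choose $k\in K$ and a sublattice $\Lambda\subset L$ of index $d$ uniformly and independently.
Run Brownian motion for time $7/n$ from $d^{-1/n}gk\Lambda$, and let $u$ be the density of the result.
Put $\Sigma=S(g)+(n-1)\log d$.
\begin{enumerate}
\item If $\Sigma\ge\frac{n^2}{2}(\log n+9\log\log n-10)$, then $\norm{u-1}_2\le 2^{-n}$.
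\item If $\Sigma\le\frac{n^2}{2}(\log n-C)$, for a suitable absolute constant $C$, then $\frac12\norm{u-1}_1\ge1-3e^{-n/3}$.
\end{enumerate}
\end{thm}

Taking $g=1$, the threshold in the theorem of Goldstein and Mayer lies between $(cn)^{n/2}$ and $(n\log^{10}n)^{n/2}$ for some absolute $c>0$.
The final Brownian step is there to make the law absolutely continuous; with high probability the logarithms of its singular values are bounded on average.

One should compare this with what the spectral gap gives.
After time $7/n$, the square of the $L^2$ norm of the heat kernel is $n^{(1/2+o(1))n^2}$.
The gap of the Laplacian has order $n^2$, so it proves mixing only at a time of order $\log n$, which is too large by a factor of $n$.
Likewise, averaging over the sublattices of prime index $d$ has norm about $d^{-1/2}$ on functions of mean zero, which proves equidistribution only for $d$ of size about $n^{n^2/2}$.
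We do not claim that the terms in $\log\log n$ are optimal.

The central idea is that the representations which come close to the gap are rare.
This is the principle behind the density hypothesis of Sarnak and Xue \cite{SX}, whose use for mixing is developed in \cite{GK1,GK2}.
That hypothesis is normally studied for a fixed group and growing level, as in Blomer's work on $GL(n)$ \cite{Bl}.
Here the level is one and the rank grows, and we prove the corresponding statement as Theorem \ref{thm:density}.
The passage from spheres to Brownian motion, by conditioning on the radial part, follows \cite{LP}.

Three substantial results are quoted.
They are the description of the discrete spectrum by M{\oe}glin and Waldspurger \cite{MW}, the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, and the recent proof by Chen and Yuan \cite{CY} of Bost's conjecture on tensor products.
The last is used once, and is not needed when $L=\Z^n$.

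\section{Background}
For spherical functions we refer to Helgason \cite[Ch.~IV]{He}, for Gaussian matrices to Muirhead \cite{Mu}, and for semistability to Grayson \cite{Gr}.
Throughout, $n$ is sufficiently large, and $C$ denotes an absolute constant which may change from line to line.
Functions on $X$ are regarded as $K$-invariant functions of a lattice, and $\norm{M}$ is the Frobenius norm of a matrix.

We normalize the Haar measure on $G$ so that Lebesgue measure on the matrices $M=D^{1/n}g$, $D>0$, is $dM=D^{n-1}\,dD\,dg$.
Then $v_n=\vol(G/\Gamma)=\zeta(2)\cdots\zeta(n)$ lies between $1$ and $3$.
By unfolding, if $g$ has density $f$ on $G$, then $gL$ has density
\begin{equation}\label{eq:unfold}
L'\mapsto v_n\sum_{g:\,gL=L'}f(g)
\end{equation}
with respect to $\omega$.
Also $\omega(\{gL:g\in B\})\le\vol(B)$ for $B\subset G$.

A Euclidean lattice $W$ of any rank and determinant is semistable if $\det(V)^{1/\rk V}$ is minimized, among the non-zero sublattices, at $V=W$.
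Duals of semistable lattices are semistable, as are orthogonal sums of semistable lattices of determinant one.
Every $W$ has a unique \emph{canonical filtration} $0=W_0\subset W_1\subset\dots\subset W$ by primitive sublattices such that $W_i/W_{i-1}=\lambda_iU_i$, where $U_i$ is semistable of determinant one and $\lambda_1<\lambda_2<\cdots$.
Quotients carry the metric given by orthogonal projection.
We write $\ell_1(W)\le\ell_2(W)\le\cdots$ for the numbers $\lambda_i$, each repeated $\rk U_i$ times.
Their product is $\det W$, and their reciprocals are the corresponding numbers for the dual $W^*$.

For a discrete set $W$, put $\vartheta_s(W)=\sum_{w\in W}e^{-\pi|w|^2/s^2}$.
If $W$ is a lattice, $x$ lies in its span and $V\subset W$ is primitive, Poisson summation gives the standard inequalities (cf.\ \cite{Ba})
\begin{equation}\label{eq:theta}
\begin{gathered}
\vartheta_s(W+x)\le\vartheta_s(W),\qquad \vartheta_s(W)\le\vartheta_s(V)\vartheta_s(W/V),\\
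\vartheta_{cs}(W)\le\max(1,c)^{\rk W}\vartheta_s(W).
\end{gathered}
\end{equation}

\begin{thm}[Regev, Stephens-Davidowitz \cite{RS}]\label{thm:RS}
There is an absolute constant $C$ with the following property.
If every sublattice of $W$ has determinant at least one and $A\ge C\log(2\rk W)$, then $\vartheta_{1/A}(W)\le\frac32$.
\end{thm}

We fix $A\asymp\log n$ so that this applies in every rank up to $n^2$.

\begin{thm}[Chen, Yuan \cite{CY}]\label{thm:CY}
The tensor product of two semistable Euclidean lattices is semistable.
\end{thm}

We turn to harmonic analysis.
Let $\rho^{(\delta)}=(\frac{\delta-1}{2},\frac{\delta-3}{2},\dots,\frac{1-\delta}{2})$ and $\rho=\rho^{(n)}$, so that $|\rho|^2=\frac{n^3-n}{12}$.
The pairing $\ip{\cdot}{\cdot}$ on $\C^n$ is bilinear.
We have
\[ S(g)=2\ip{\rho}{H}=2\sum_{k=1}^{n-1}\log\|\wedge^kg\|_{\mathrm{op}}, \]
so $S(gg')\le S(g)+S(g')$.
Let $a(g)$ be the vector of logarithms of the Gram--Schmidt lengths of the columns of $g$.
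The same formula shows that $2\ip{\rho}{a(g)}\le S(g)$.

For $\mu\in\C^n$ with sum zero and a bi-$K$-invariant probability measure $\eta$ on $G$, the spherical function and spherical transform are
\[ \varphi_\mu(g)=\int_Ke^{\ip{\mu-\rho}{a(gk)}}dk,\qquad \hat\eta(\mu)=\int_G\varphi_\mu\,d\eta=\int_Ge^{\ip{\mu-\rho}{a(g)}}d\eta(g). \]
Both are symmetric in $\mu$, equal to $1$ at $\rho$, log-convex for real $\mu$, and bounded by their values at $\re\mu$.
We put $R_\eta\psi(L)=\int\psi(gL)\,d\eta(g)$.
The heat operator at time $t$ is $R_{\eta_t}$, where
\begin{equation}\label{eq:heat}
\hat\eta_t(\mu)=e^{t(\ip{\mu}{\mu}-|\rho|^2)}.
\end{equation}

Let $b_n(d)$ be the number of sublattices of index $d$ in $\Z^n$, and let $h_k$ be the complete symmetric polynomial of degree $k$.
The function $b_n$ is multiplicative, with $b_n(q^k)=h_k(1,q,\dots,q^{n-1})$ for primes $q$.
Hence
\begin{equation}\label{eq:b}
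d^{n-1}\le b_n(d)\le n^{\log_2d}d^{n-1},\qquad b_r(q^k)\le4q^{k(r-1)}\quad(r\ge1).
\end{equation}
The Hecke operator $T_d$ averages a function over the sublattices of index $d$, rescaled to covolume one, and its adjoint $T_d^*$ averages over the superlattices.
The operators $R_\eta$, $T_d$ and $T_d^*$ all commute.

\begin{thm}[Langlands \cite{La}; M{\oe}glin, Waldspurger \cite{MW}]\label{thm:MW}
The space $L^2(X)$ is a direct integral over parameters
\[ \pi=\sigma_1[\delta_1]\boxplus\sigma_2[\delta_2]\boxplus\cdots,\qquad\sum n_i\delta_i=n, \]
where $\sigma_i$ is an everywhere unramified unitary cuspidal representation of $GL(n_i)$ over $\Q$.
At a place $v$, the Langlands parameter $\mu_v=\mu_v(\pi)\in\C^n$ consists of the numbers $\mu_v(\sigma_i)_j+\rho^{(\delta_i)}_l$, and the entries of $\mu_\infty$ have sum zero.
The operators $R_\eta$ and $T_d$ act by multiplication by $\hat\eta(\mu_\infty)$ and
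\[ \hat T_d(\pi)=\frac{d^{(n-1)/2}}{b_n(d)}\prod_{q^k\|d}h_k\left(q^{\mu_{q,1}},\dots,q^{\mu_{q,n}}\right). \]
\end{thm}

The real parts of the entries of $\mu_v(\sigma_i)$ have sum zero and lie in $[-\frac12,\frac12]$; see \cite{JS,LRS}.
If $n_i=1$, then $\sigma_i=|\cdot|^{i\tau}$ for a real $\tau$, and $\mu_v(\sigma_i)=i\tau$ at every place.

\section{Methods}
From now on $L\in X$ is semistable, and we put
\[ t_0=\frac7n,\qquad P=R_{\eta_{t_0}},\qquad p=p_{t_0}(L,\cdot). \]
Note that $\norm{p}_2^2=p_{2t_0}(L,L)$ is finite.
Define the \emph{defect} of a parameter by
\[ m(\pi)=n-\max_i\delta_i, \]
and let $E_m$ be the spectral projection to the parameters of defect $m$.
Defect zero gives the constants, defect one gives the most degenerate Eisenstein series, and defect $n-1$ gives the generic spectrum.
In section \ref{sec:density} we prove:

\begin{thm}\label{thm:density}
For $1\le m\le n-1$,
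\[ \norm{E_mp}_2^2\le\mathcal V^{m/n},\qquad\text{where}\quad\mathcal V=(Cn\log^6n)^{n^2/2}. \]
\end{thm}

The number $\mathcal V$ plays the role of the volume of $X$, measured at the scale of bounded linear distortion.
By Lemma \ref{lem:param} below, the exponent of integrability $q$ of a representation of defect $m$ satisfies $\frac2q=\frac mn+O(\frac1n)$.
The bound thus has the shape $\mathcal V^{2/q}$ of the density hypothesis.
It holds at every semistable point, and it includes the continuous spectrum.

For an operator $Q=R_\eta T_d$, write $\hat Q(0)$ for its multiplier with every $\mu_v$ set to zero.
The density theorem implies that $Q$ mixes as soon as $\hat Q(0)^2$ is smaller than the reciprocal of the volume:

\begin{thm}\label{thm:criterion}
There is an absolute constant $C$ with the following property.
Let $Q=R_\eta T_d$, and let $u$ be the density of the measure $\psi\mapsto PQ\psi(L)$.
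If $\hat Q(0)^2\le(Cn\log^6n)^{-n^2/2}$, then $\norm{u-1}_2\le2^{-n}$.
\end{thm}

We do not estimate the sum of the heat kernel over $\Gamma$ directly.
Instead we compare it with a Gaussian on all integral matrices, as in the work of Godement and Jacquet \cite{GJ}, to which Poisson summation applies.
Let $M$ be a random $n\times n$ matrix with density
\[ Z^{-1}|\det M|e^{-\pi\norm{M}^2},\qquad Z=\pi^{-\frac{n+1}{2}}\Gamma\left(\tfrac{n+1}{2}\right), \]
and let $\nu$ be the law of $M/|\det M|^{1/n}\in G$.
The Gram--Schmidt lengths of $M$ are independent, and the $j$-th has density proportional to $x^{n+1-j}e^{-\pi x^2}$.
So for $\xi\in\C^n$ with sum zero and $\re\xi_j>j-n-2$,
\begin{equation}\label{eq:bartlett}
\int_Ge^{\ip{\xi}{a(g)}}d\nu(g)=\prod_{j=1}^n\frac{\Gamma\left(\frac{n+2-j+\xi_j}{2}\right)}{\Gamma\left(\frac{n+2-j}{2}\right)},
\quad\text{and}\quad
\hat\nu(\mu)=\prod_{j=1}^n\frac{\Gamma\left(\frac{n+3}{4}+\frac{\mu_j}{2}\right)}{\Gamma\left(\frac{j+1}{2}\right)}.
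\end{equation}
Let $u_d$ be the density of the measure $\psi\mapsto R_\nu T_d^*\psi(L)$.
With a large absolute constant $C_0$, put
\[ Y=C_0\sqrt n\,A^3,\qquad d_0=Y^n. \]
Section \ref{sec:kernel} contains the arithmetic input:

\begin{prop}\label{prop:meansquare}
For any set $\D$ of prime powers in $[d_0,2^nd_0]$,
\[ \Big\|\sum_{d\in\D}u_d\Big\|_2^2\le C^nd_0|\D|. \]
\end{prop}

We also need three lemmas on the spectral parameters and spherical functions, with their dependence on $n$ made explicit.
Put $m'=m$ if $m<\frac n2$, and $m'=m-2$ otherwise.

\begin{lem}\label{lem:param}
Let $\pi$ have defect $m\ge1$, put $\delta=n-m$, and let $v$ be any place.
\begin{enumerate}
\item The vector $\re\mu_v$ lies in the convex hull of the permutations of $(1-\frac{m'}{n})\rho$.
\item Some entry of $\mu_v$ has real part at least $\frac{\delta-1}{2}$.
\item If $m<\frac n2$, there is a real $\tau=\tau(\pi)$, independent of $v$, such that $\mu_v$ consists of the $\delta$ numbers $i\tau+\rho^{(\delta)}_l$ and $m$ further numbers whose real parts are at most $\frac{m-1}{2}$ in absolute value.
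\end{enumerate}
\end{lem}

\begin{lem}\label{lem:gamma}
If $\pi$ has defect $m\ge1$ and $\mu=\mu_\infty(\pi)$, then
\[ |\hat\eta_{t_0}(\mu)|\le C^{nm}e^{-|\im\mu|^2/n}|\hat\nu(\mu)|. \]
\end{lem}

\begin{lem}\label{lem:radial}\
\begin{enumerate}
\item For $g\in G$, we have $\varphi_0(g)^2\le(\log n)^{n^2}\exp\big(-(1-\frac{1}{\log n})S(g)\big)$.
\item We have $\int_{S(g)\le n^2\log n}e^{-S(g)}\,dg\le(C/n)^{n^2/2}$.
\item For $t\le1$, the set where $\big|S(g)-4t|\rho|^2\big|>2n^2$ has $\eta_t$-measure at most $2e^{-n/3}$.
\end{enumerate}
\end{lem}

Their proofs are independent of the intervening sections and are postponed to section \ref{sec:bounds}.
Theorem \ref{thm:criterion} and the results of the introduction are deduced in section \ref{sec:applications}.

\section{Evaluation of the Gaussian Kernel}\label{sec:kernel}

\subsection{Two counting lemmas}
The first extends Theorem \ref{thm:RS} to arbitrary lattices by means of the canonical filtration, in the manner of \cite{RS}.

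\begin{lem}\label{lem:theta}
If $\rk W\le n^2$ and $s>0$, then
\[ \vartheta_s(W)\le\frac32\prod_j\max\left(1,\frac{As}{\ell_j(W)}\right). \]
\end{lem}

\begin{proof}
By \eqref{eq:theta},
\[ \vartheta_s(W)\le\prod_i\vartheta_{s/\lambda_i}(U_i)\le\vartheta_{1/A}\Big(\bigoplus_iU_i\Big)\prod_i\max\left(1,\frac{As}{\lambda_i}\right)^{\rk U_i}, \]
and Theorem \ref{thm:RS} applies to the direct sum.
\end{proof}

\begin{lem}\label{lem:eisenstein}
For $1\le r\le n-1$, the sum over the primitive sublattices $V\subset L^*$ of rank $r$ satisfies
\[ \sum_V\det(V)^{-n-1}\le(CA^2)^{nr}. \]
\end{lem}

\begin{proof}
Since $L^*$ is semistable of determinant one, each $\ell_j=\ell_j(V)$ is at least $1$.
Fix $j$, let $W$ be the first term of rank at least $j$ in the canonical filtration of $V$, and put $s=A\ell_j$.
Then $\ell_1(W^*)=1/\ell_j$, so Lemma \ref{lem:theta} gives $\vartheta_{1/s}(W^*)\le\frac32$.
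By Poisson summation, $\vartheta_s(W+x)\ge\frac13\vartheta_s(W)$ for every $x$ in the span of $W$.
On the other hand, if $x$ has distance $R$ from $W$, then
\[ \vartheta_s(W+x)\le e^{-3\pi R^2/4s^2}\vartheta_{2s}(W+x)\le2^ne^{-3\pi R^2/4s^2}\vartheta_s(W). \]
Hence $W$ has covering radius at most $\sqrt n\,s$.
A lattice is spanned by its vectors of length at most twice the covering radius, so $V$ contains linearly independent vectors $w_1,\dots,w_r$ with $|w_j|\le2\sqrt n\,A\ell_j$.
These determine $V$, because $V$ is primitive.

Now sort the $V$ by the integers $k_j\ge0$ with $2^{k_j}\le\ell_j<2^{k_j+1}$, and put $s_j=4A2^{k_j}$.
By Lemma \ref{lem:theta}, the number of choices for $w_j$ is at most
\[ e^{\pi n}\vartheta_{s_j}(L^*)\le(CA^22^{k_j})^n. \]
As $\det V\ge\prod2^{k_j}$, the sum is at most $(CA^2)^{nr}\big(\sum_{k\ge0}2^{-k}\big)^r$.
\end{proof}

\subsection{The pointwise bound}
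We begin the proof of Proposition \ref{prop:meansquare}.
The density of $\nu$ at $g$ is $Z^{-1}\int_0^\infty D^ne^{-\pi D^{2/n}\norm{g}^2}dD$.
The function $u_d$ is the density of
\begin{equation}\label{eq:Lprime}
L'=d^{1/n}g\Lambda,
\end{equation}
where $g$ has law $\nu$ and $\Lambda\supset L$ is an independent uniform superlattice of index $d$.
For a given $L'$, the map $(g,\Lambda)\mapsto N=d^{1/n}g$ is a bijection from the solutions of \eqref{eq:Lprime} to the matrices with $NL\subset L'$ and $|\det N|=d$.
So \eqref{eq:unfold} and the substitution $D=d\cdot w$ give
\[ u_d(L')=\frac{v_nd^{n+1}}{Zb_n(d)}\int_0^\infty w^n\sum_{\substack{NL\subset L'\\|\det N|=d}}e^{-\pi w^{2/n}\norm{N}^2}\,dw. \]
Summing over $\D$ and using \eqref{eq:b},
\[ \sum_{d\in\D}u_d(L')\le\frac{C^nd_0^2}{Z}\int_0^\infty F(w)\,dw,\qquad F(w)=w^n\sum_{\substack{NL\subset L'\\|\det N|\ge d_0}}e^{-\pi w^{2/n}\norm{N}^2}. \]

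Put
\[ s=\frac{\sqrt n}{Y}=\frac{1}{C_0A^3},\qquad w_0=s^n=\frac{n^{n/2}}{d_0},\qquad\Theta(L')=\vartheta_s(L\otimes L'^*). \]
The matrices with $NL\subset L'$ form a lattice of determinant one, whose dual is isometric to $L\otimes L'^*$.
For $w\le w_0$ we drop the condition on $\det N$ and apply Poisson summation, which gives
\[ F(w)\le\vartheta_{w^{1/n}}(L\otimes L'^*)\le\Theta(L'). \]
For $w=yw_0$ with $y\ge1$, we use $w_0^{2/n}\norm{N}^2\ge w_0^{2/n}n|\det N|^{2/n}\ge n^2$ and $y^{2/n}-1\ge\frac2n\log y$ to get
\[ F(w)\le y^ne^{-\pi n^2(y^{2/n}-1)}F(w_0)\le y^{n-2\pi n}\Theta(L'). \]
Thus $\int_0^\infty F\le2w_0\Theta(L')$.
Since $n^{n/2}\le C^nZ$, we conclude that
\begin{equation}\label{eq:pointwise}
\sum_{d\in\D}u_d\le C^nd_0\,\Theta.
\end{equation}

\subsection{The mean square}
By \eqref{eq:pointwise}, the proposition will follow from
\begin{equation}\label{eq:meantheta}
\int_Xu_d\,\Theta\,d\omega\le C\qquad(d\in\D).
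\end{equation}
By Theorem \ref{thm:CY}, tensoring the canonical filtration of $L'^*$ with $L$ gives the canonical filtration of $L\otimes L'^*$.
(For $L=\Z^n$ this is clear, as the tensor product is then an orthogonal sum.)
So each $\ell_j(L'^*)$ is repeated $n$ times, and Lemma \ref{lem:theta} gives
\[ \Theta(L')\le\tfrac32\kappa^n,\qquad\kappa=\prod_{j=1}^n\max\left(1,\frac{As}{\ell_j(L'^*)}\right). \]
Here $\kappa\ge1$, and $\kappa=(As)^{\rk V}/\det V$ for a term $V$ of the canonical filtration of $L'^*$.
The cases $V=0$ and $V=L'^*$ give values at most $1$, so
\begin{equation}\label{eq:thetabound}
\Theta(L')\le\frac32+\frac32\sum_{r=1}^{n-1}(As)^{(n+1)r}\sum_{\substack{V\subset L'^*\text{ primitive}\\\rk V=r}}\det(V)^{-n-1}.
\end{equation}

We now average over \eqref{eq:Lprime}.
We have $L'^*=d^{-1/n}\,{}^tg^{-1}\Lambda^*$, where $\Lambda^*\subset L^*$ is a uniform sublattice of index $d$.
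Each $V$ is the image of $V_0\cap\Lambda^*$ for a unique primitive $V_0\subset L^*$ of rank $r$, and
\[ \det V=\det(V_0)\cdot Id^{-r/n}\cdot J. \]
Here $I=[V_0:V_0\cap\Lambda^*]$, and $J$ is the factor by which ${}^tg^{-1}$ multiplies volumes in the span of $V_0$.
For a fixed $V_0$, these are independent random variables.

The number of $\Lambda^*$ with a given value of $I$ is $b_r(I)b_{n-r}(d/I)I^{n-r}$.
By \eqref{eq:b}, this value has probability at most $16(I/d)^r$, so
\[ \mathbb E\big(Id^{-r/n}\big)^{-n-1}\le16d^{r/n}\sum_{I\mid d}I^{r-n-1}\le32(2Y)^r. \]

Since $|\det g|=1$, the number $J$ is also the factor by which $g$ multiplies volumes in the orthogonal complement of $V_0$.
It therefore has the law of $e^{a_1(g)+\dots+a_{n-r}(g)}$.
Put $\theta=r/n$.
The entries of $a(g)$ have sum zero, so $\mathbb EJ^{-n-1}$ is given by \eqref{eq:bartlett} with $\xi_j=-r-\theta$ for $j\le n-r$ and $\xi_j=n-r+1-\theta$ for $j>n-r$.
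After reordering the factors,
\[ \mathbb EJ^{-n-1}=\prod_{i=2}^{n-r+1}\frac{\Gamma(\frac{i-\theta}{2})}{\Gamma(\frac i2)}\prod_{i=n-r+2}^{n+1}\frac{\Gamma(\frac{i+1-\theta}{2})}{\Gamma(\frac i2)}\le C^nn^r. \]

Combining these with Lemma \ref{lem:eisenstein} and $AsY=A\sqrt n\le2^n$, the term $r$ in \eqref{eq:thetabound} has mean at most
\[ (As)^{(n+1)r}\cdot32(2Y)^r\cdot C^nn^r\cdot(CA^2)^{nr}\le(CA^3s)^{nr}=(C/C_0)^{nr}, \]
with $C$ independent of $C_0$.
We fix $C_0\ge2C$, which proves \eqref{eq:meantheta} and Proposition \ref{prop:meansquare}.

\section{The Density Theorem}\label{sec:density}

\subsection{Comparison of the kernels}
Write $Q_d=R_\nu T_d^*$.
For continuous $\psi$ of compact support,
\[ \int(P\psi)u_d\,d\omega=Q_dP\psi(L)=PQ_d\psi(L)=\int(Q_d\psi)p\,d\omega, \]
so $P^*u_d=Q_d^*p$ in $L^2(X)$.
Let $\D$ be as in Proposition \ref{prop:meansquare}, and let $\beta_d$ be complex numbers of modulus one.
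Then
\[ R_\nu^*\Big(\sum_{d\in\D}\beta_dT_d\Big)p=P^*\sum_{d\in\D}\beta_du_d. \]
Let $\Omega$ be a measurable set of parameters of defect $m$, with spectral projection $E_\Omega$.
On $\Omega$ we divide by the multiplier on the left.
Since $|\sum\beta_du_d|\le\sum u_d$, Lemma \ref{lem:gamma} and Proposition \ref{prop:meansquare} give
\begin{equation}\label{eq:compare}
\norm{E_\Omega p}_2^2\le C^{nm}d_0|\D|\,\sup_{\pi\in\Omega}\frac{e^{-2|\im\mu_\infty|^2/n}}{\big|\sum_{d\in\D}\beta_d\hat T_d(\pi)\big|^2}.
\end{equation}
It remains to choose $\D$ and $\beta_d$ so that the denominator is large.
As before, $\delta=n-m$.

\subsection{Large defect}
Suppose $m\ge\frac n2$.
We use a power sum argument of the kind found in \cite{Bl}.
Put $\alpha_j=2^{\mu_{2,j}}$, ordered so that $\alpha_1$ has the largest modulus.
By Lemma \ref{lem:param}(2), $|\alpha_1|\ge2^{(\delta-1)/2}$.
Multiplying $\sum_kh_k(\alpha)z^k=\prod_j(1-\alpha_jz)^{-1}$ by $\prod_{j\ge2}(1-\alpha_jz)$ gives
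\[ \alpha_1^k=\sum_{j=0}^{n-1}(-1)^je_j(\alpha_2,\dots,\alpha_n)h_{k-j}(\alpha), \]
where the elementary symmetric polynomials satisfy $|e_j|\le\binom{n-1}{j}|\alpha_1|^j$.
So among any $n$ consecutive values of $k\ge0$ there is one with $|h_k(\alpha)|\ge2^{1-n}|\alpha_1|^k$.
By \eqref{eq:b}, one of the $n$ powers $d=2^k$ in $[d_0,2^nd_0)$ satisfies
\[ |\hat T_d(\pi)|\ge2^{-n-1}d^{-m/2}. \]
We partition the parameters of defect $m$ according to the first such $d$, and apply \eqref{eq:compare} with $\D=\{d\}$.
This gives $\norm{E_mp}_2^2\le C^{nm}d_0^{m+1}$.
In this range $d_0\le C^{nm}$, so
\begin{equation}\label{eq:density}
\norm{E_mp}_2^2\le(CY)^{nm}.
\end{equation}

\subsection{Small defect}
Suppose $m<\frac n2$.
The extra factor $d_0$ can no longer be absorbed, and we remove it by taking for $\D$ all the primes in $[d_0,2d_0]$.
By Lemma \ref{lem:param}(3), one entry of $\mu_q$ equals $\frac{\delta-1}{2}+i\tau$, and all others have real part at most $\frac{\delta-2}{2}$.
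Hence, for $q\in\D$,
\[ \hat T_q(\pi)=\frac{q^{n-1}}{b_n(q)}\,q^{-\frac m2+i\tau}\left(1+O(nq^{-1/2})\right), \]
where the first factor lies in $[\frac12,1]$.

For an integer $\tau_0$, let $\Omega$ be the set of parameters of defect $m$ with $|\tau-\tau_0|\le\frac12$, and take $\beta_q=q^{-i\tau_0}$.
The numbers $q^{i(\tau-\tau_0)}$ lie on an arc of length at most $\frac12\log2$, so on $\Omega$
\[ \Big|\sum_{q\in\D}\beta_q\hat T_q(\pi)\Big|\ge C^{-1}|\D|(2d_0)^{-m/2}. \]
Moreover $2|\im\mu_\infty|^2/n\ge2\delta\tau^2/n\ge\tau^2$, and $d_0/|\D|\le C\log d_0\le C^n$ by Chebyshev's bound.
Summing \eqref{eq:compare} over $\tau_0$, we obtain \eqref{eq:density} again.
Since $Y^2\asymp n\log^6n$, this proves Theorem \ref{thm:density}.

\section{Applications}\label{sec:applications}

\subsection{The mixing criterion}
We prove Theorem \ref{thm:criterion}.
The multiplier $\hat Q(\pi)$ is a product of local factors $f_v(\mu_v)$.
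Each is symmetric, log-convex on real vectors and bounded by its value at $\re\mu_v$, and satisfies $f_v(\rho)=1$.
If $\pi$ has defect $m\ge1$, then Lemma \ref{lem:param}(1) gives
\[ |f_v(\mu_v)|\le f_v\left((1-\tfrac{m'}{n})\rho\right)\le f_v(0)^{m'/n}, \]
and so $|\hat Q(\pi)|\le\hat Q(0)^{m'/n}$.

We may replace $m$ by $m'$ on the right of \eqref{eq:density}, since they differ only when $m\ge\frac n2$, and then $(CY)^{2n}\le C^{nm'}$.
Now $u=Q^*p$ and $E_0u=1$, and each value of $m'$ occurs at most twice.
Therefore
\[ \norm{u-1}_2^2=\sum_{m=1}^{n-1}\norm{Q^*E_mp}_2^2\le2\sum_{j\ge1}\left((CY)^n\hat Q(0)^{2/n}\right)^j. \]
If the constant in the hypothesis is large enough, the bracket is at most $8^{-n}$, and the theorem follows.

\subsection{Hecke points and spheres}
We prove Theorem \ref{thm:hecke}.
Its density $u$ is that of Theorem \ref{thm:criterion}, with $\eta$ the bi-$K$-invariant probability measure on $KgK$, for which $\hat\eta(0)=\varphi_0(g)$.
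Since $h_k(1,\dots,1)\le n^k$, the Hecke factor of $\hat Q(0)$ is at most $d^{\log_2n-(n-1)/2}$.
As $2\log_2n\le\frac{n-1}{\log n}$, Lemma \ref{lem:radial}(1) gives
\[ \hat Q(0)^2\le(\log n)^{n^2}\exp\left(-\left(1-\tfrac{1}{\log n}\right)\Sigma\right). \]
In case (1), this is at most $(C^{-1}n\log^7n)^{-n^2/2}$, so Theorem \ref{thm:criterion} applies.

In case (2), let $g'$ be the Brownian step.
By Lemma \ref{lem:radial}(3), $S(g')\le5n^2$ with probability at least $1-2e^{-n/3}$, and then $S(g'gk)\le S(g)+5n^2$.
By Lemma \ref{lem:radial}(2), the resulting lattice then lies in a fixed set of $\omega$-measure at most
\[ b_n(d)e^{S(g)+5n^2}(C/n)^{n^2/2}. \]
Here $\log d\le n\log n$, so \eqref{eq:b} gives $b_n(d)\le e^{n^2}d^{n-1}$.
The measure is thus at most $e^\Sigma(C/n)^{n^2/2}$, which is less than $e^{-n^2}$ if the constant in (2) is large enough.

\subsection{Brownian motion}
We prove Theorem \ref{thm:cutoff}.
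Both distances are non-increasing in $t$, so it is enough to consider the four endpoints.
We have
\begin{align*}
4t_-|\rho|^2&=\tfrac{n^2-1}{2}(\log n-3\log\log n),\\
4t_+|\rho|^2&=\tfrac{n^2-1}{2}(\log n+9\log\log n),
\end{align*}
and $4t_0|\rho|^2\le\frac73n^2$.

At time $t_+$, we condition on the double coset $KgK$ reached at time $t_+-t_0$.
By Lemma \ref{lem:radial}(3), the hypothesis of Theorem \ref{thm:hecke}(1) holds, with $d=1$, with probability at least $1-2e^{-n/3}$.
So the total variation distance is at most $2^{-n}+2e^{-n/3}$.

At time $t_-$, the same lemma gives $S(g)\le\frac{n^2}{2}(\log n-3\log\log n+4)$ with probability at least $1-2e^{-n/3}$.
By Lemma \ref{lem:radial}(2), the corresponding lattices $gL$ have measure at most $(C/\log^3n)^{n^2/2}$, so the distance tends to $1$.

At time $2t_+$, we take $\eta=\eta_{2t_+-t_0}$ and $d=1$ in Theorem \ref{thm:criterion}.
It applies because, by \eqref{eq:heat},
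\[ \hat\eta(0)^2=e^{-(4t_+-2t_0)|\rho|^2}\le(C^{-1}n\log^9n)^{-n^2/2}. \]

Finally, let $t=2t_-$, let $f$ be the density of $\eta_t$ on $G$, and let $B=\{S(g)\le n^2\log n\}$.
Then
\[ \Big(\int_Gf\varphi_0\,dg\Big)^2=e^{-2t|\rho|^2}\ge\left(\frac{\log^3n}{n}\right)^{n^2/2}. \]
By Lemma \ref{lem:radial}(1), $\varphi_0\le\frac12e^{-t|\rho|^2}$ outside $B$, so $B$ contributes at least half of the integral.
Parts (1) and (2) of that lemma give $\int_B\varphi_0^2\,dg\le(C\log^2n/n)^{n^2/2}$.
By the Cauchy--Schwarz inequality, $\int_Gf^2\,dg\ge(C^{-1}\log n)^{n^2/2}$.
Squaring \eqref{eq:unfold} and keeping the diagonal terms shows that $\norm{p_t(L,\cdot)}_2^2\ge v_n\int_Gf^2\,dg$, which tends to infinity.

\section{Bounds for the Spherical Transforms}\label{sec:bounds}

\subsection{The Langlands parameters}
We prove Lemma \ref{lem:param}.
Part (2) holds because some entry of each $\mu_v(\sigma_i)$ has non-negative real part.
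If $m<\frac n2$, then $\delta>\frac n2$, so the block with $\delta_i=\delta$ is unique and has $n_i=1$.
The real parts in any block are bounded in absolute value by $\frac{\delta_i-1}{2}$ if $n_i=1$ and by $\frac{\delta_i}{2}$ otherwise, hence always by $\frac{n_i\delta_i-1}{2}$.
This gives (3).

For (1), let $F(z)=\frac12z(1-z)$.
The sum of the $k$ largest entries of $\rho^{(\delta)}$ is $\delta^2F(k/\delta)$.
Consider a block of size $N_i=n_i\delta_i$, and choose $k_i$ of its entries.
By the concavity of $F$, the $n_i$ copies of $\rho^{(\delta_i)}$ contribute at most $\delta_iN_iF(k_i/N_i)$ to the sum of their real parts.
The parameters of $\sigma_i$ contribute nothing if $n_i=1$, and otherwise at most
\[ \tfrac12\min(k_i,N_i-k_i)\le2N_iF(k_i/N_i). \]
Put $\delta_i'=\delta_i$ if $n_i=1$, and $\delta_i'=\delta_i+2$ otherwise.
Then $\delta_i'\le n-m'$.
This is clear for $m\ge\frac n2$, while for $m<\frac n2$ a block with $n_i\ge2$ has $\delta_i+2\le\frac m2+2\le\delta$.
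By concavity again, the sum of any $k$ entries of $\re\mu_v$ is at most
\[ (n-m')\sum_iN_iF(k_i/N_i)\le\left(1-\tfrac{m'}{n}\right)n^2F(k/n). \]
The sum of all entries is zero, so $\re\mu_v$ is majorized by $(1-\frac{m'}{n})\rho$, which is (1).

\subsection{The gamma factors}
We prove Lemma \ref{lem:gamma}.
Write $\mu=x+iy$, with $x$ in decreasing order.
By Lemma \ref{lem:param}(1), $|x|\le|\rho|$, so \eqref{eq:heat} gives $|\hat\eta_{t_0}(\mu)|\le e^{-7|y|^2/n}$.
It therefore suffices to prove
\begin{equation}\label{eq:twogamma}
\hat\nu(x)\ge C^{-nm},\qquad|\hat\nu(x+iy)|\ge\hat\nu(x)e^{-2nm-6|y|^2/n}.
\end{equation}

We have $|x_j-\rho_j|\le2m$ for every $j$.
For $m\ge\frac n2$ this is trivial.
For $m<\frac n2$, the vector $x$ is obtained by inserting $m$ numbers into $\rho^{(\delta)}$ within its range, and so $|x_j-\rho_j|\le\frac m2$.
The function $\log\hat\nu$ is convex and vanishes at $\rho$, and $\sum(x_j-\rho_j)=0$.
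Hence \eqref{eq:bartlett} gives
\begin{align*}
\log\hat\nu(x)&\ge\frac12\sum_{j=1}^n\left(\frac{\Gamma'}{\Gamma}\left(\frac{n+2-j}{2}\right)-\log n\right)(x_j-\rho_j)\\
&\ge-m\sum_{j=1}^n\left(C+\log\frac{n}{n+1-j}\right)\ge-Cnm.
\end{align*}

For the second inequality, put $z_j=\frac{n+3}{4}+\frac{x_j}{2}\ge1$.
For real $z\ge1$ and $w$,
\[ \left|\frac{\Gamma(z)}{\Gamma(z+iw)}\right|^2=\prod_{k\ge0}\left(1+\frac{w^2}{(z+k)^2}\right)\le\min\left(e^{\pi|w|},e^{2w^2/z}\right), \]
so
\[ \log\frac{\hat\nu(x)}{|\hat\nu(x+iy)|}\le\sum_{j=1}^n\min\left(|y_j|,\frac{y_j^2}{4z_j}\right). \]
If $m\ge\frac n2$, we use $\sum|y_j|\le n^2+|y|^2/n$.
If $m<\frac n2$, we use Lemma \ref{lem:param}(3).
The $\delta$ entries $i\tau+\rho^{(\delta)}_l$ have $z_j\ge\frac m4$ and contribute at most $n\tau^2/m$.
The other $m$ entries have $z_j\ge\frac n8$ and contribute at most $2|y|^2/n$.
Their imaginary parts have sum $-\delta\tau$, so $|y|^2\ge\delta^2\tau^2/m$, and thus $n\tau^2/m\le4|y|^2/n$.
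This proves \eqref{eq:twogamma}.

\subsection{The radial part}
We prove Lemma \ref{lem:radial}.
Let $\bar N$ be the lower triangular unipotent group, with its measure normalized by $\int_{\bar N}e^{-2\ip{\rho}{a(\bar n)}}d\bar n=1$.
The formulae of Harish-Chandra and of Gindikin and Karpelevich \cite[Ch.~IV, \S6]{He} state that, for $z>0$,
\begin{gather*}
\varphi_{z\rho}(e^H)=e^{(z-1)\ip{\rho}{H}}\int_{\bar N}e^{(z-1)\ip{\rho}{a(e^H\bar ne^{-H})}}e^{-(z+1)\ip{\rho}{a(\bar n)}}\,d\bar n,\\
\int_{\bar N}e^{-(z+1)\ip{\rho}{a(\bar n)}}\,d\bar n=\prod_{i<j}\frac{B\left(\frac12,\frac{z(j-i)}{2}\right)}{B\left(\frac12,\frac{j-i}{2}\right)}.
\end{gather*}
We have $\ip{\rho}{a(\cdot)}\ge0$ on $\bar N$, and $xB(\frac12,x)=\sqrt\pi\,\Gamma(x+1)/\Gamma(x+\frac12)$ is increasing.
Therefore
\begin{equation}\label{eq:HC}
\varphi_{z\rho}(g)\le z^{-n^2/2}e^{(z-1)S(g)/2}\qquad(0<z\le1),
\end{equation}
and the reverse inequality holds for $z\ge1$.
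By symmetry and convexity, $\varphi_0\le\varphi_{z\rho}$, so the choice $z=1/\log n$ gives (1).

The Jacobian of the singular value decomposition shows that, on bi-$K$-invariant functions,
\[ dg=2^{-n}\Bigg(\prod_{j=1}^n\frac{2\pi^{j/2}}{\Gamma(j/2)}\Bigg)^2\prod_{i<j}2\sinh(H_i-H_j)\,dH_1\cdots dH_{n-1}. \]
By Stirling's formula the constant is at most $(C/n)^{n^2/2}$, and the last product is at most $e^{S(g)}$.
Since $|H_j|\le S(g)$, the range of $H$ in (2) has volume at most $(2n^2\log n)^n\le C^{n^2}$.
This proves (2).

For (3), take $\epsilon=1/n$.
From $2\ip{\rho}{a(g)}\le S(g)$ and the reverse of \eqref{eq:HC}, together with \eqref{eq:heat},
\begin{align*}
\int e^{-\epsilon S/2}\,d\eta_t&\le\hat\eta_t((1-\epsilon)\rho)=e^{(-2\epsilon+\epsilon^2)t|\rho|^2},\\
\int e^{\epsilon S/2}\,d\eta_t&\le(1+\epsilon)^{n^2/2}\hat\eta_t((1+\epsilon)\rho)\le e^{n/2}e^{(2\epsilon+\epsilon^2)t|\rho|^2}.
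\end{align*}
As $\epsilon^2t|\rho|^2\le n/12$, Markov's inequality bounds each tail by $e^{-n+n/2+n/12}\le e^{-n/3}$.

\end{document}
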